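\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}_m}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\perf}{\operatorname{perf}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}{Corollary}
\newtheorem{mq}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
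\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Homological mirror symmetry for open subsets]{Fully wrapped homological mirror symmetry for Zariski open subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $n\geq 3$, the derived category of the complement of an arbitrary hypersurface in the torus $\G^n$ over $\Z$ is the fully wrapped Fukaya category of a Weinstein manifold of real dimension $2n$. No stop, superpotential or B--field is used. The resulting B--models include varieties of log general type, such as the pair of pants and $\mathcal{M}_{0,n+3}$. We then prove that, over $\Q$ and up to a torus factor, fully wrapped Fukaya categories of framed Weinstein manifolds are closed under quotients by finitely many objects. In particular, every Zariski open subset of a mirror is stably a mirror.
\end{abstract}
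\maketitle

\section{Introduction}

Let $X$ be a Weinstein manifold of real dimension $2n$, and let $\W(X)$ be its fully wrapped Fukaya category. We call a scheme or Deligne--Mumford stack $Y$ a \emph{mirror} of $X$ if there is a quasi-equivalence
\begin{align}\label{HMS}
\W(X)\simeq D^b\Coh(Y)
\end{align}
of $\Z$-graded categories. Throughout, this word refers to the fully wrapped category, with no stops. The condition is restrictive, since $\W(X)$ is a smooth Calabi--Yau category of dimension $n$.

In dimension one, Lekili and Polishchuk \cite{LP} proved \eqref{HMS} for cycles of nodal orbifold curves. Habermann \cite{Hab} allowed generic stabilisers, and deduced the curve case of the conjecture of Lekili and Ueda \cite{LU} on Milnor fibres of invertible polynomials. In higher dimensions there are equivalences of this form for log Calabi--Yau surfaces \cite{HK, Var}, for unions of toric varieties \cite{GS}, and for classes of cluster varieties \cite{GL, Hla}. All of these B--models come from log Calabi--Yau geometry. For instance, in the cycles of \cite{Hab} the smooth part of every component is a gerbe over $\G$, and one never meets a projective line with three punctures.

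The Calabi--Yau property of $D^b\Coh(Y)$ does not explain this, because it is inherited by every open subset of $Y$. This suggests the following test of the scope of \eqref{HMS}.

\begin{mq}\label{Question}
Is a Zariski open subset of a mirror again a mirror? In particular, can a mirror be of log general type?
\end{mq}

Our first result shows that, from dimension three onwards, one may remove any hypersurface with integer coefficients from a torus. A \emph{framing} of $X$ is a stable trivialisation of its complex tangent bundle, and it is used to grade $\W(X)$.

\begin{mthm}\label{TorusThm}
Let $f_1,\dots,f_r\in\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$, where $r\geq1$ and $n\geq 4r-1$, and let $U\subseteq\G^n$ be the complement of their common zero locus. Then there is a simply connected framed Weinstein manifold $X$ of real dimension $2n$ such that, for every commutative ring $R$, there is a quasi-equivalence
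\begin{align*}
\W(X;R)\simeq\perf U_R
\end{align*}
of $\Z$-graded pre-triangulated $A_\infty$-categories over $R$. In particular, this holds for the complement of any hypersurface when $n\geq3$.
\end{mthm}

The choice $f=1+x_1+\dots+x_n$ gives the $n$-dimensional pair of pants, and $f=\prod_i(x_i-1)\prod_{i<j}(x_i-x_j)$ gives $\mathcal{M}_{0,n+3}$. Over $\Q$ we obtain the complement of every essential affine hyperplane arrangement of dimension at least three. These varieties appear here on the \emph{B--side}. Their usual A--model is found by viewing $U$ as the hypersurface $\{y=f\}\subseteq\G^{n+1}$. It is a Landau--Ginzburg model of complex dimension $n+2$, see \cite{Nad, AA}. To our knowledge, Theorem \ref{TorusThm} gives the first instances of \eqref{HMS} in which $Y$ has positive dimension and is of log general type.

\begin{rmk}\label{DimOne}
The statement about hypersurfaces is false for $n=1$. The even symplectic cohomology of a connected framed surface other than the disc or annulus is $\C[z_1,\dots,z_b]/(z_iz_j,\ i\neq j)$, with one generator for each boundary component. All its units are constant, whereas a proper open subset of $\G$ has two independent non-constant units. We do not know what happens for $n=2$.
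\end{rmk}

For a general Weinstein manifold we answer Question \ref{Question} up to a torus factor. The result does not require a commutative mirror.

\begin{mthm}\label{StableThm}
Let $X$ be a framed Weinstein manifold of real dimension $2n\geq2$, and let $E_1,\dots,E_s$ be any objects of $\W(X;\Q)$. Then there is an integer $\ell$, a framed Weinstein manifold $X'$ of real dimension $2n+2\ell$, and a quasi-equivalence
\begin{align*}
\W(X';\Q)\simeq\big(\W(X;\Q)/\langle E_1,\dots,E_s\rangle\big)\otimes\Q[\Z^\ell].
\end{align*}
\end{mthm}

\begin{mcor}\label{OpenCor}
\begin{enumerate}
\item Let $Y$ be a separated Deligne--Mumford stack of finite type over $\Q$ which is a mirror of a framed Weinstein manifold, and let $U\subseteq Y$ be open. Then $U\times\G^\ell$ is a mirror of a framed Weinstein manifold for some $\ell$.
\item Let $\mathcal{C}$ be a cycle of nodal stacky curves over $\C$ as in \cite[Theorem 2]{Hab}. Let $S$ be a finite set of smooth points which, on each component, is defined over $\Q$ in the toric coordinate. Then $(\mathcal{C}\setminus S)\times\G^\ell$ is a mirror of a framed Weinstein manifold for some $\ell$.
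\end{enumerate}
\end{mcor}

\begin{rmk}
By Remark \ref{DimOne}, the torus factor cannot be omitted in general. We give no bound on $\ell$, and our proof of Theorem \ref{StableThm} needs rational coefficients.
\end{rmk}

In \cite{LP, Hab}, the equivalence \eqref{HMS} is accompanied by an equivalence between the compact Fukaya category $\cF(X)$ and the perfect complexes with proper support. Our examples show that the second statement does not follow from the first, even when the first holds over $\Z$ and $Y\rightarrow\Spec\Z$ is smooth and surjective.

\begin{mthm}\label{CompactThm}
Suppose that $r=1$ and that $f_1$ has at least two terms. Then the manifold $X$ of Theorem \ref{TorusThm} contains no closed embedded exact Lagrangian brane.
\end{mthm}

The closest earlier work is that of Lazarev and Sylvan \cite{LS}. Removing a regular Lagrangian disc from a Weinstein domain gives another Weinstein domain \cite{EGL}, whose wrapped category is the quotient by that disc \cite{GPSDescent}. Lazarev and Sylvan apply this to discs introduced by Abouzaid and Seidel \cite{ASRecomb}, and thereby invert any finite set of primes when $n\geq5$. They also prove that Weinstein subdomains of $T^*M$ give no other non-zero localisations when $M$ is closed, simply connected and spin, and they expect the same when $\pi_1(M)$ is infinite. One should therefore not expect the manifolds of Theorem \ref{TorusThm} to be subdomains of $T^*T^n$.

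Our strategy is to enlarge the manifold before removing anything. We represent the object to be killed by a Lagrangian which is diffeomorphic to a domain in $\R^n$ with connected boundary. Such a Lagrangian can carry a large fundamental group, and this is what records the exponents of $f$. On the other hand, it becomes a disc after \emph{subcritical} handles are attached to the ambient manifold, and these do not change the wrapped category. The idea of working modulo subcritical handles and stabilisation appears in \cite{LST}. For Theorem \ref{StableThm} we also use the comparison with sheaves of Ganatra, Pardon and Shende, together with a variant of their embedding trick \cite{GPSMicro}.

\subsection{Structure of paper}
Section \ref{LocSection} contains the surgery which is used in both constructions. Theorem \ref{TorusThm} is proved in Section \ref{TorusSection}, and Theorem \ref{StableThm} in Section \ref{StableSection}. In Section \ref{AppSection} we deduce Corollary \ref{OpenCor} and Theorem \ref{CompactThm}. The general results on which we rely are stated in Appendix \ref{Appendix}.

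\subsection{Conventions}
Weinstein manifolds are of finite type, and we use the same letter for a domain and its completion. In real dimension $2n$, a handle is \emph{subcritical} if its index is less than $n$. A framing determines the grading and orientation data for $\W(X)$, as in \cite[Section 5]{GPSMicro}. The coefficients are $\Z$ unless indicated, and $\W(X;R)=\W(X)\otimes R$. We take split-closed triangulated envelopes of all Fukaya categories, quotients and tensor products. All functors on sheaves are derived. We write $T^n$ for the real torus, with its standard parallelisation.

\section{Localisation on the A--side}\label{LocSection}

In this section we show how to kill certain Lagrangians in $\W(X)$ without changing the dimension of $X$, and we describe a supply of such Lagrangians.

\subsection{Planar Lagrangians}
Suppose that a Weinstein cobordism $Z$ is attached to a Weinstein domain $X_0$. Its \emph{attaching locus} is the compact set of points of $\partial X_0$ whose forward Liouville trajectory converges to a critical point of $Z$. A Lagrangian in $X_0$ whose Legendrian boundary misses this locus extends by the Liouville flow to a cylindrical Lagrangian in $X_0\cup Z$, which we denote by the same letter.

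For a compact manifold with boundary $L$, let $D^*L$ be its cotangent disc bundle with the convex Weinstein structure. This has one handle for each handle of $L$, of the same index, and the Liouville field is tangent to the zero section. We call a cylindrical Lagrangian $L\subseteq X$ \emph{regular} if, after a Weinstein homotopy of $X$ and an isotopy of $L$, the pair $(X,L)$ is obtained from $(D^*L,L)$ by attaching a cobordism whose attaching locus misses $\partial L$. This is the notion of \cite{EGL}, in the form given by Lemma 2.2 there.

\begin{rmk}\label{Persist}
If $L$ is regular in $X_0$ and the attaching locus of $Z$ misses $\partial L$, then $L$ is regular in $X_0\cup Z$. Indeed, a deformation of $(X_0,L)$ is followed on the boundary by a contact isotopy, along which we drag the attaching map of $Z$.
\end{rmk}

\begin{defn}
Let $X$ be framed and of real dimension $2n$. A regular Lagrangian $L\subseteq X$ is \emph{planar} if $L$ and $\partial L$ are connected and non-empty, and we are given:
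\begin{itemize}
\item a smooth embedding $L\hookrightarrow\R^n$, and
\item a homotopy from the resulting trivialisation of $TL\otimes\C=TX|_L$ to the framing of $X$, through stable trivialisations.
\end{itemize}
\end{defn}

The homotopy trivialises the stable Lagrangian Gauss map of $L$, and so makes $L$ an object of $\W(X)$.

\begin{prop}\label{Kill}
Let $L$ be a planar Lagrangian in a framed Weinstein manifold $X$ of real dimension $2n\geq6$. Then there is a framed Weinstein manifold $X_L$ of the same dimension with
\begin{align*}
\W(X_L)\simeq\W(X)/\langle L\rangle.
\end{align*}
If $X$ is connected and $\pi_1(L)\rightarrow\pi_1(X)$ is surjective, then $X_L$ is simply connected.
\end{prop}

\begin{proof}
Write $X=D^*L\cup Z$, where the attaching locus of $Z$ misses $\partial L$, and regard $L$ as a subset of the interior of a large disc $D^n\subseteq\R^n$. Since $\partial L$ is connected, it separates $\R^n$ into exactly two components. Therefore $D^n\setminus\operatorname{int}L$ is a connected cobordism from $\partial L$ to $S^{n-1}$, and it has a handle decomposition with indices between $1$ and $n-1$. It follows that
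\begin{align*}
D^*D^n=D^*L\cup V,
\end{align*}
where $V$ is a Weinstein cobordism with only subcritical handles, whose attaching locus lies in $\partial L$.

The attaching loci of $V$ and $Z$ are disjoint, so the two cobordisms may be attached in either order. Put
\begin{align*}
X^+:=X\cup V=D^*D^n\cup Z.
\end{align*}
This is homotopy equivalent to $X\cup_LD^n$. The given homotopy glues the framing of $X$ to the standard framing of $TD^n\otimes\C$, so $X^+$ is framed, and the brane structure of $L$ extends over $D^n$. As $V$ is subcritical, Theorem \ref{Viterbo} shows that restriction is a quasi-equivalence $\W(X^+)\simeq\W(X)$ which sends $D^n$ to $L$.

The second description of $X^+$ shows that $D^n$ is a regular disc. By Theorem \ref{hPrinciple}(1), after a Weinstein homotopy we have $X^+=X_L\cup H$, where $X_L$ is a Weinstein domain and $H$ is a handle of index $n$ with cocore $D^n$. Applying Theorem \ref{Viterbo} again gives
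\begin{align*}
\W(X_L)\simeq\W(X^+)/\langle D^n\rangle\simeq\W(X)/\langle L\rangle.
\end{align*}
Finally, $\pi_1(X_L)=\pi_1(X^+)$ because $n\geq3$, and $\pi_1(X^+)$ is the quotient of $\pi_1(X)$ by the normal closure of the image of $\pi_1(L)$.
\end{proof}

\subsection{Graphs over domains}\label{Graphs}
Let $Q$ be either $T^n$ or $D^n$, so that $D^*Q$ completes to $T^*T^n$ or to $\C^n$. Let $N\subseteq\operatorname{int}Q$ be a compact domain with non-empty smooth boundary, and let $N_-\subseteq\partial N$ be a compact domain, possibly empty. We construct a Lagrangian $L(N,N_-)$. When $N$ is a ball, it is the disc used in \cite{ASRecomb, LS}.

Let $\widehat N=N\cup\big(\partial N\times[1,\infty)\big)$, with coordinate $t$ on the end and dual coordinate $\tau$. The completion of $D^*N$ is $T^*\widehat N$, with a Liouville field which over the end is
\begin{align}\label{EndField}
p\,\partial_p+\tfrac12(t\,\partial_t+\tau\,\partial_\tau).
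\end{align}
Here $p$ denotes the fibre coordinates of $T^*\partial N$. Choose $h:\partial N\rightarrow\R$ having $0$ as a regular value, with $N_-=\{h\leq0\}$. Choose a Morse function $g:\widehat N\rightarrow\R$ which equals $t^2h$ on the end, and let $L_s$ be the graph of $s\,dg$.

Over the end we have $dg=(t^2dh,\,2th)$. This is nowhere zero, and its graph is invariant under \eqref{EndField}. Therefore $L_s$, $s\in[0,1]$, is an isotopy of cylindrical exact Lagrangians which starts at the zero section, and $\partial L_s$ is disjoint from $\partial L_0=\partial N$ for $s>0$. Moreover, the Liouville form has a primitive on $L_s$ which vanishes over the end.

A Morse function on $Q$ having $N$ as a sublevel set presents $D^*Q$ as the result of attaching a cobordism to $D^*N$, with attaching locus inside $\partial N$. By Remark \ref{Persist},
\begin{align*}
L(N,N_-):=L_1
\end{align*}
is a regular Lagrangian in $D^*Q$, diffeomorphic to $N$. We give it the brane structure carried over from the zero section. The framing of $D^*Q$ is the complexification of the parallelisation of $Q$, and so we have:

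\begin{lem}\label{PlanarLem}
Suppose that $N$ and $\partial N$ are connected, and that there is an embedding $N\hookrightarrow\R^n$ whose differential is homotopic to the parallelisation of $Q$. Then $L(N,N_-)$ is planar, with the above brane structure. \qed
\end{lem}

\begin{rmk}\label{Conormal}
Let $L_N$ be the conormal Lagrangian of \cite[Section 5.5]{GPSMicro}, obtained by smoothing the union of $N$ and its outward conormal. Taking $h=1$, both $L_N$ and $L(N,\emptyset)$ are, in a collar, the product of $\partial N$ with a curve in $T^*\R$ which leaves the zero section along a ray in the upper half plane. Rotating this ray gives an isotopy between them. Thus, if $N\subseteq\R^n$ and $\partial N$ are connected, then $L_N$ is planar in $\C^n$.
\end{rmk}

\section{Open subsets of tori}\label{TorusSection}

Let $A=\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$ be the group ring of $\pi_1(T^n)$. A prime $\mathfrak{p}\subset A$ with residue field $\kappa(\mathfrak{p})$ determines a rank one local system $\xi_\mathfrak{p}$ over $\kappa(\mathfrak{p})$ on $T^n$. In this section we find a planar Lagrangian in $T^*T^n$ whose mirror complex has a prescribed support.

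\subsection{Supports}

\begin{lem}\label{Support}
The quasi-equivalence $\W(T^*T^n)\simeq\perf A$ can be chosen so that the support of $L(N,N_-)$ is
\begin{align*}
\{\mathfrak{p}\ |\ H_*(N,N_-;\xi_\mathfrak{p})\neq0\}.
\end{align*}
\end{lem}

\begin{proof}
By Theorem \ref{TorusFacts}(1), $\mathfrak{p}$ lies in the support exactly when the Floer cohomology of $L(N,N_-)$ with the zero section, equipped with $\xi_\mathfrak{p}$, is non-zero. No wrapping is needed, as the zero section is compact.

All intersection points lie in $D^*N$, and the primitives of both Lagrangians vanish outside it. The integrated maximum principle \cite[Lemma 7.2]{ASViterbo} therefore confines all strips to $D^*N$. So we must compute the Floer cohomology of $L_1$ and $(L_0,\xi_\mathfrak{p})$ there. Since $\partial L_s$ and $\partial L_0$ are disjoint for all $s>0$, we may replace $L_1$ by $L_s$ with $s$ small. Floer's comparison \cite{Floer} then identifies the Floer complex with the Morse complex of $g$, with local coefficients.

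The function $|dg|$ is bounded below on the end of $\widehat N$. Hence the Morse complex computes the homology of $(\widehat N,\{g\leq-C\})$ for large $C$, and this pair is homotopy equivalent to $(N,N_-)$. Changing the conventions for the Floer complex replaces this homology by its dual, or $\xi_\mathfrak{p}$ by its inverse. The latter is corrected by the automorphism $x_i\mapsto x_i^{-1}$ of $A$.
\end{proof}

\subsection{Realising polynomials}
The next lemma is the classical way of prescribing an Alexander polynomial by Fox calculus.

\begin{lem}\label{Complexes}
Given $f_1,\dots,f_r\in A$, there are connected finite complexes $K_0$ and $K$, of dimensions at most $2r-1$ and $r$, and maps $K_0\xrightarrow{j}K\rightarrow T^n$ with the following properties.
\begin{enumerate}
\item The map $\pi_1(K)\rightarrow\pi_1(T^n)$ is surjective.
\item The map $j$ is an isomorphism on homology with coefficients in $\xi_\mathfrak{p}$ if and only if some $f_i$ does not lie in $\mathfrak{p}$.
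\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $r=1$, and write $f=\sum_vc_vx^v$. Let $K$ be the wedge of circles $a_1,\dots,a_n,b$. Map it to $T^n$ by sending $a_i$ to $x_i$ and $b$ to the constant loop. Let $K_0$ be the wedge of circles $a_1,\dots,a_n,c$, and define
\begin{align*}
j(a_i)=a_i,\qquad j(c)=\prod_v a^v\,b^{c_v}\,(a^v)^{-1},
\end{align*}
where $a^v=a_1^{v_1}\cdots a_n^{v_n}$ and the product is taken in any order. On cellular chains with coefficients in $A$, the map $j$ fixes the vertex and the cells $a_i$. The loop $b$ has trivial monodromy, so the contributions of $a^v$ and of its inverse cancel in each factor, and $c\mapsto f\cdot b$. The cone of $j$ is therefore homotopy equivalent to $A\xrightarrow{f}A$.

In general, let $M_i$ be the mapping cylinder of the map $K_{0,i}\rightarrow K_i$ just constructed for $f_i$. It has dimension two. Form the product of pairs
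\begin{align*}
(M,K_0):=\prod_{i=1}^r(M_i,K_{0,i}).
\end{align*}
Then $K_0$ is connected of dimension $2r-1$, and $M$ deformation retracts onto $K:=\prod_iK_i$. Map $K$ to $T^n$ by adding the maps on the factors. The pullback of $\xi_\mathfrak{p}$ is an exterior product. By the K\"unneth formula, the chain complex of $(M,K_0)$ is then quasi-isomorphic to a shift of the Koszul complex of $f_1,\dots,f_r$ over $\kappa(\mathfrak{p})$. This is acyclic exactly when some $f_i$ is non-zero in $\kappa(\mathfrak{p})$.
\end{proof}

\begin{lem}\label{Domain}
If $n\geq4r-1$, there is a pair $(N,N_-)$ in $T^n$ which satisfies the hypotheses of Lemma \ref{PlanarLem}, such that $\pi_1(N)\rightarrow\pi_1(T^n)$ is surjective, and such that $H_*(N,N_-;\xi_\mathfrak{p})\neq0$ exactly when $f_1,\dots,f_r\in\mathfrak{p}$.
\end{lem}

\begin{proof}
Take $K_0$ and $K$ from Lemma \ref{Complexes}, and replace them by simplicial complexes of the same dimensions. Both dimensions are less than $n/2$. By general position we may assume that $K$ is embedded in $T^n$.

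An open regular neighbourhood of $K$ is a parallelised open manifold. By \cite{Hirsch}, it has an immersion into $\R^n$ whose differential is homotopic to the parallelisation. After a small perturbation this immersion is injective on $K$, and hence it is an embedding on a smaller compact smooth regular neighbourhood $H$ of $K$.

By general position again, $j$ is homotopic to an embedding of $K_0$ in $\operatorname{int}H$. Let $H_0\subseteq\operatorname{int}H$ be a smooth regular neighbourhood of its image. Both complexes are connected and of codimension at least two, so $\partial H$, $\partial H_0$ and $H\setminus\operatorname{int}H_0$ are connected. Choose a properly embedded arc in $H\setminus\operatorname{int}H_0$ from $\partial H_0$ to $\partial H$, and let $H_1$ be the union of $H_0$ with a thin closed tube around it. Define, with corners rounded,
\begin{align*}
N:=\overline{H\setminus H_1},\qquad N_-:=N\cap H_1.
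\end{align*}

The boundary of $N$ is the connected sum of $\partial H$ and $\partial H_0$, so it is connected. We have removed from $H$ a neighbourhood of a complex of codimension at least two. Hence $N$ is connected, and $\pi_1(N)$ surjects onto $\pi_1(H)$, and so onto $\pi_1(T^n)$. The embedding of $H$ in $\R^n$ restricts to the required embedding of $N$. Finally, by excision and because $H_1$ deformation retracts onto $H_0$,
\begin{align*}
H_*(N,N_-;\xi_\mathfrak{p})\simeq H_*(H,H_1;\xi_\mathfrak{p})\simeq H_*(H,H_0;\xi_\mathfrak{p}).
\end{align*}
This is the homology of the cone of $j$, so the last claim follows from Lemma \ref{Complexes}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TorusThm}]
Let $L=L(N,N_-)\subseteq T^*T^n$ for the pair of Lemma \ref{Domain}. It is planar by Lemma \ref{PlanarLem}. By Lemma \ref{Support}, the corresponding perfect complex is supported exactly on $\{f_1=\dots=f_r=0\}$. Let $X=(T^*T^n)_L$ be the simply connected manifold given by Proposition \ref{Kill}. Using Theorem \ref{TorusFacts}(2), we find
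\begin{align*}
\W(X)\simeq(\perf A)/\langle L\rangle\simeq\perf U.
\end{align*}
Tensoring with $R$ gives the statement for all coefficient rings.
\end{proof}

\section{Stable localisation}\label{StableSection}

Let $X$ be a framed Weinstein manifold of real dimension $2n\geq2$, and put $d=n+3$. In this section the coefficients are $\Q$. We first move the category $\W(X)$ into a standard ball, where it is described by sheaves. We then realise a given object by a conormal Lagrangian, which is planar by Remark \ref{Conormal}.

\subsection{Reduction to a ball}
By Theorem \ref{Sheaves}(3), we may assume that $X$ is real analytic, with subanalytic core $\mathfrak{c}$. The manifold $X\times T^*T^3$ contains the sector $X\times T^*D^3$. The convex completion of this sector is $P=X\times\C^3$, and its boundary hypersurface is $F=X\times D^*S^2\subseteq\partial P$. Equivalently, $X\times T^*T^3$ is obtained from $P$ by attaching a cobordism whose attaching locus is the core $\mathfrak{c}\times S^2$ of $F$.

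\begin{lem}\label{Ball}
One can attach subcritical handles to $P$, away from the core of $F$, so that the result $B$ is Weinstein homotopic to the standard ball in $\C^d$, and the framing of $P$ extends over $B$.
\end{lem}

\begin{proof}
The domain $P$ has real dimension $2d$, and its handles have index at most $n$. In particular, its framing comes from an unstable trivialisation $TP\simeq\C^d$. By \cite{Hirsch} and general position, $P$ embeds smoothly in the interior of a ball $B\subseteq\C^d$, with differential homotopic to this trivialisation.

Let $V=B\setminus\operatorname{int}P$. It is homotopy equivalent to the complement in $B$ of a complex of dimension $n$, so the pair $(V,\partial B)$ is $(2d-n-3)$-connected. Since $2d-n-3\leq2d-4$, the theorem of Wall \cite{Wall} gives a handle decomposition of $V$ on $\partial B$ with no handles of index at most $2d-n-3$. Dually, $V$ is built on $\partial P$ with handles of index at most $n+2=d-1$.

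By the choice of embedding, the symplectic form of $P$ and its framing extend over $B$ as a non-degenerate two-form with a complex framing. Theorem \ref{hPrinciple}(2) extends the Weinstein structure over these handles, and Theorem \ref{hPrinciple}(3) shows that the result is standard.

The attaching locus of $V$ has dimension at most $d-2$, and the core of $F$ has dimension at most $d-1$. As $\dim\partial P=2d-1$, a generic contact isotopy makes them disjoint.
\end{proof}

Shrink $F$ towards its core, so that it survives to $\partial B$. Attaching the handles of Lemma \ref{Ball} to $X\times T^*T^3$ gives a framed Weinstein manifold $X_1$, which contains the sector corresponding to the pair $(B,F)$.

We identify $B$ with the convex completion of the sector $T^*\R^d$, so that $S^*\R^d$ is the complement in $\partial B$ of the unknot $\partial_\infty\R^d$. Any compact proper subset of the standard sphere can be moved into any given Darboux ball by a contact isotopy. We may therefore assume that
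\begin{align}\label{HalfSpace}
F\subseteq\{(q,p)\in S^*\R^d\ |\ p_d>0\}.
\end{align}
By Theorem \ref{Sheaves}(3), a further small isotopy makes the core $\Lambda$ of $F$ a compact subanalytic isotropic subset of $S^*\R^d$.

For $m\geq0$, let $\Lambda_m\subseteq S^{2(d+m)-1}$ be the boundary at infinity of $\operatorname{cone}(\Lambda)\times\R^m\subseteq\C^d\times\C^m$, and put
\begin{align*}
\cD_m:=\W(\C^{d+m},\Lambda_m).
\end{align*}
This is the category of the product of the sector of $(B,F)$ with $T^*D^m$, which is a subsector of $X_1\times T^*T^m$. For the product Weinstein structure, $X_1\times T^*T^m$ is obtained from the ball in $\C^{d+m}$ by attaching a cobordism with attaching locus $\Lambda_m$.

The K\"unneth formula and invariance under subcritical handles (Theorem \ref{Sectors}) give
\begin{align}\label{Kunneth}
\cD_m\simeq\W(X),\qquad \W(X_1\times T^*T^m)\simeq\cD_m\otimes\Q[\Z^{m+3}].
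\end{align}
Both results are natural for inclusions of sectors, and the inclusion $T^*D^{k}\subseteq T^*T^{k}$ induces extension of scalars from $\Q$ to $\Q[\Z^k]$. Hence the functor $\cD_m\rightarrow\W(X_1\times T^*T^m)$ is extension of scalars under \eqref{Kunneth}.

\subsection{Sheaves}
Let $\Sh_0$ be the category of sheaves of complexes of $\Q$-vector spaces on $\R^d$ which have compact support, and whose microsupport at infinity lies in $\Lambda$. Write $\Sh_0^c$ for its compact objects, and $\pi:\R^{d+m}\rightarrow\R^d$ for the projection.

\begin{lem}\label{SheafLem}
For each $m\geq0$ there is a quasi-equivalence $\sigma_m:\cD_m^{\mathrm{op}}\simeq\Sh_0^c$ with the following property. If $N\subseteq\R^{d+m}$ is a compact domain whose outward conormal misses $\Lambda\times\R^m$, then $\sigma_m(L_N)$ corepresents the functor $\cG\mapsto\Gamma(\operatorname{int}N,\pi^*\cG)$. Moreover, $\Gamma(\R^d,\cG)=0$ for every $\cG\in\Sh_0$.
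\end{lem}

\begin{proof}
Pullback by $\pi$ identifies $\Sh_\Lambda(\R^d)$ with $\Sh_{\Lambda\times\R^m}(\R^{d+m})$. Theorem \ref{Sheaves} therefore gives
\begin{align*}
\W(T^*\R^{d+m},\Lambda\times\R^m)^{\mathrm{op}}\simeq\Sh_\Lambda(\R^d)^c,
\end{align*}
and $L_N$ corepresents the stated functor.

The stopped sector on the left is the product of $(\C^d,\Lambda\sqcup\partial_\infty\R^d)$ with $(\C^m,\partial_\infty\R^m)$. We obtain $\cD_m$ from it by removing the stop $\partial_\infty\R^d$ from the first factor. The linking discs of the part removed are the cotangent fibres at points $(q,y)$ with $|q|$ large, and these corepresent the stalk at $q$. So, by stop removal, $\cD_m^{\mathrm{op}}$ consists of the compact objects in the category of sheaves whose stalk at $q$ vanishes. A sheaf in $\Sh_\Lambda(\R^d)$ is locally constant outside a large ball, so this category is $\Sh_0$.

For the last claim, \eqref{HalfSpace} shows that $-dq_d$ never lies in the microsupport of $\cG$. By the microlocal Morse lemma \cite[Corollary 5.4.19]{KS}, the complex $\Gamma(\{q_d>a\},\cG)$ is independent of $a$. It vanishes for $a\gg0$, and equals $\Gamma(\R^d,\cG)$ for $a\ll0$.
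\end{proof}

\subsection{Realising objects}
The following lemma is the only place where we need rational coefficients.

\begin{lem}\label{Realise}
Let $\cS_0$ be a finite poset, and let $G:\cS_0\rightarrow\perf\Q$ be a diagram. Then there is an integer $e$, a finite poset $\cP$, and an order preserving map $\rho:\cP\rightarrow\cS_0$ with the following property. The spaces $Y(s):=|\rho^{-1}(\leq s)|$ are simply connected, and there is a quasi-isomorphism of diagrams
\begin{align*}
C_*(Y;\Q)\simeq\Q\oplus G[e],
\end{align*}
where $\Q$ denotes the constant diagram.
\end{lem}

\begin{proof}
Let $Y$ and $Y'$ be $\cS_0$-diagrams of finite spectra. We claim that
\begin{align*}
[Y,Y']\otimes\Q\simeq H^0\Hom\big(C_*(Y;\Q),C_*(Y';\Q)\big).
\end{align*}
If $Y$ is freely generated by a sphere at one element of $\cS_0$, this is the equality of rational stable homotopy and rational homology. A general $Y$ is a finite extension of such diagrams, so the claim follows.

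Consequently, every morphism between the rational chains of two such diagrams is realised after multiplication by a non-zero integer, and this does not change its cone. The realisable diagrams are thus closed under cones and shifts. They include the representable diagrams, and hence all diagrams. A diagram of finite spectra has finitely many cells, so a high suspension of it comes from a diagram $Y$ of finite pointed simply connected complexes. The basepoints split off the constant diagram, giving $C_*(Y;\Q)\simeq\Q\oplus G[e]$.

It remains to replace $Y$ by an equivalent diagram of the stated form. We build a finite simplicial complex whose simplices are labelled by elements of $\cS_0$, by induction along a linear extension of $\cS_0$. At the step for $s$, the union of the simplices with label $<s$ has a map to $Y(s)$. After subdividing, we attach a simplicial mapping cylinder of this map, and give the new simplices the label $s$. The subcomplexes with labels $\leq s$ then form a diagram equivalent to $Y$. Let $\cP$ be the face poset of the resulting complex, and let $\rho$ be the label.
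\end{proof}

\begin{prop}\label{RealiseProp}
Let $E\in\Sh_0^c$. For some $m$, there is a compact simply connected domain $N\subseteq\R^{d+m}$ with connected smooth boundary, whose outward conormal misses $\Lambda\times\R^m$, and such that $\sigma_m(L_N)$ is a shift of $E\oplus E[1]$.
\end{prop}

\begin{proof}
Choose a subanalytic Whitney triangulation $\cS$ of $\R^d$ whose conormal contains $\Lambda$, and for which the closed balls of integer radius are subcomplexes. We identify an $\cS$-constructible sheaf with the diagram of its stalks on the face poset.

By Theorem \ref{Sheaves}(1) and stop removal, the left adjoint $\Sh_\cS(\R^d)^c\rightarrow\Sh_0^c$ of the inclusion is a Verdier quotient up to direct summands. The object $E\oplus E[1]$ is the cone of an idempotent endomorphism of an object of that quotient. It is therefore the image of some $G\in\Sh_\cS(\R^d)^c$.

The object $G$ is built from the constant sheaves on the stars of finitely many simplices. Let $D$ be a closed ball of integer radius whose interior contains these simplices and the projection of $\Lambda$, and let $\cS_0$ be its face poset. Then $G$ is the left Kan extension of a diagram $G_0:\cS_0\rightarrow\perf\Q$, and every $\cG\in\Sh_0$ is supported in $D$. For such $\cG$ we have
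\begin{align*}
\Hom(E\oplus E[1],\cG)\simeq\Hom_{\cS_0}(G_0,\cG|_{\cS_0}).
\end{align*}

Apply Lemma \ref{Realise} to $G_0$, and let $K=|\cP|$. This is the homotopy colimit of a diagram of simply connected spaces over the contractible poset $\cS_0$, so it is simply connected. Identify $|\cS_0|$ with $D$ by barycentric subdivision. The map $|\rho|:K\rightarrow D$ sends the open simplex $p_0<\dots<p_k$ into the stratum $\rho(p_k)$. Hence, naturally in $\cG\in\Sh_0$,
\begin{align}\label{Sections}
\begin{split}
\Gamma(K,|\rho|^*\cG)&\simeq\operatorname*{holim}_{\cP}\,\cG\circ\rho\simeq\Hom_{\cS_0}\big(C_*(Y;\Q),\cG|_{\cS_0}\big)\\
&\simeq\Gamma(D,\cG)\oplus\Hom(E\oplus E[1],\cG)[-e].
\end{split}
\end{align}
The second step holds because $C_*(Y;\Q)$ is the left Kan extension along $\rho$ of the constant diagram. The summand $\Gamma(D,\cG)$ vanishes by Lemma \ref{SheafLem}.

Choose a linear embedding $\iota:K\hookrightarrow\R^m$. Using $(|\rho|,\iota)$, we regard $K$ as a compact subanalytic subset of $\R^{d+m}$, of codimension at least $d\geq4$, on which $\pi$ restricts to $|\rho|$. Let $\delta\geq0$ be a proper subanalytic $C^2$ function on $\R^{d+m}$ with zero set $K$, see \cite{DM}.

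The union of the zero section and the cone on $\Lambda\times\R^m$ is closed, conic, subanalytic and isotropic. By the microlocal Bertini--Sard argument \cite[Proposition 8.3.12]{KS}, there is an $\varepsilon>0$ such that $d\delta$ avoids this set on $\{0<\delta\leq\varepsilon\}$. Put $N=\{\delta\leq\varepsilon\}$. The sublevel sets of $\delta$ form a basis of neighbourhoods of $K$. So $N$ is homotopy equivalent to $K$, and the microlocal Morse lemma gives
\begin{align*}
\Gamma(\operatorname{int}N,\pi^*\cG)\simeq\Gamma(K,|\rho|^*\cG).
\end{align*}
Since $K$ has codimension at least two, $N\setminus K\cong\partial N\times(0,\varepsilon]$ is connected. A $C^1$-small perturbation makes $\partial N$ smooth and preserves all of these properties. The proposition now follows from \eqref{Sections}, Lemma \ref{SheafLem} and the Yoneda lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{StableThm}]
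Let $E\in\Sh_0^c$ be the image of $\bigoplus_iE_i$ under $\W(X)^{\mathrm{op}}\simeq\cD_0^{\mathrm{op}}\simeq\Sh_0^c$, and take $m$ and $N$ from Proposition \ref{RealiseProp}. The objects $E$ and $E\oplus E[1]$ split-generate the same subcategory. Therefore $\sigma_m$ and $\sigma_0$ give
\begin{align}\label{Quotient}
\cD_m/\langle L_N\rangle\simeq\big(\Sh_0^c/\langle E\rangle\big)^{\mathrm{op}}\simeq\W(X)/\langle E_1,\dots,E_s\rangle.
\end{align}

By Remark \ref{Conormal}, $L_N$ is planar in $\C^{d+m}$. Its boundary misses the attaching locus $\Lambda_m$, and a ball has only one framing up to homotopy. By Remark \ref{Persist}, it is therefore planar in $X_1\times T^*T^m$. Its brane structure is unique up to shift, because $N$ is simply connected.

Let $X'=(X_1\times T^*T^m)_{L_N}$, and put $\ell=m+3$. Proposition \ref{Kill} and \eqref{Kunneth} give
\begin{align*}
\W(X')\simeq\big(\cD_m\otimes\Q[\Z^\ell]\big)/\langle L_N\otimes\Q[\Z^\ell]\rangle\simeq\big(\cD_m/\langle L_N\rangle\big)\otimes\Q[\Z^\ell].
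\end{align*}
Combining this with \eqref{Quotient} proves the theorem.
\end{proof}

\section{Applications}\label{AppSection}

\subsection{Open subsets of mirrors}

\begin{proof}[Proof of Corollary \ref{OpenCor}]
For (1), the category $D^b\Coh(U)$ is the quotient of $D^b\Coh(Y)$ by the complexes supported on $Y\setminus U$. This subcategory is split-generated by finitely many objects. Indeed, one stratifies $Y\setminus U$ by smooth substacks, each of whose derived categories has a split-generator, and uses noetherian induction. Since
\begin{align*}
D^b\Coh(U)\otimes\Q[\Z^\ell]\simeq D^b\Coh(U\times\G^\ell),
\end{align*}
the claim follows from Theorem \ref{StableThm}.

For (2), \cite[Theorem 3]{Hab} gives $\W(\Sigma;\C)\simeq D^b\Coh(\mathcal{C})$ for a surface $\Sigma$ graded by a vector field, that is, by a framing. This equivalence is a localisation of an equivalence with the modules over a quiver with monomial relations. By \cite{HKK}, the same quiver computes the partially wrapped category of $\Sigma$ over $\Q$.

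For the $i^{\text{th}}$ component, and for each character of its generic stabiliser, the quiver contains two parallel paths $x_i^{r_{i,-}}$ and $y_i^{r_{i,+}}$. Their ratio is the toric coordinate. Let $M$ be the companion matrix of a rational polynomial which defines $S$ on this component. The cones of the morphisms
\begin{align*}
x_i^{r_{i,-}}\otimes\mathrm{id}-y_i^{r_{i,+}}\otimes M
\end{align*}
define objects of $\W(\Sigma;\Q)$. Over $\C$ they become the structure sheaves of the points of $S$, twisted by all characters of the stabilisers. They therefore split-generate the complexes supported on $S$. We apply Theorem \ref{StableThm} to these objects, and tensor with $\C$.
\end{proof}

\subsection{The compact Fukaya category}

\begin{proof}[Proof of Theorem \ref{CompactThm}]
We work over $\C$. The variety $U$ is affine, and $U\neq\G^n$. Suppose that $L\subseteq X$ is a closed connected exact Lagrangian brane, and let $T'$ be the torus of characters of $H_1(L;\Z)/\mathrm{torsion}$. For $\xi\in T'$, the brane $(L,\xi)$ corresponds to a complex $M_\xi$ on $U$ with finite dimensional cohomology, and
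\begin{align*}
\Ext^*(M_\xi,M_{\xi'})\simeq H^*(L;\xi^{-1}\xi').
\end{align*}

Since $\Ext^0(M_\xi,M_\xi)=\C$, the complex $M_\xi$ is supported at a single point $u(\xi)$. If it had cohomology in two different degrees, a non-zero map from its top cohomology to its bottom cohomology would give a negative self-extension. It is therefore a shifted module of finite length. Its only endomorphisms are scalars, so it is a shift of the skyscraper at $u(\xi)$. It follows that $\dim T'=\dim\Ext^1(M_\xi,M_\xi)=n$. Moreover, $u$ is injective. Indeed, the shift is independent of $\xi$, as we see next, and $H^0(L;\xi^{-1}\xi')=0$ for $\xi\neq\xi'$.

Take the Floer complex of the object mirror to $\mathcal{O}_U$ with $L$, equipped with the universal local system over $\mathcal{O}(T')$. This is a perfect complex on $T'$ whose fibres $M_\xi$ are one-dimensional, so it is a shifted line bundle. The action of $\mathcal{O}(U)$ on its cohomology is a ring homomorphism $\mathcal{O}(U)\rightarrow\mathcal{O}(T')$, and this shows that $u:T'\rightarrow U$ is a morphism of varieties.

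Every morphism $T'\rightarrow\G^n$ is a translate of a homomorphism. An injective one is surjective, because the two tori have the same dimension. This contradicts $U\neq\G^n$.
\end{proof}

\begin{rmk}
The domains of \cite{LS} contain no closed exact Lagrangians because their categories vanish in some characteristic. If the coefficients of $f_1$ are coprime, then the category in Theorem \ref{CompactThm} has non-zero proper objects over every field.
\end{rmk}

\appendix
\section{Wrapped Fukaya categories}\label{Appendix}

Here we state the general results quoted above, in the forms in which we use them.

\begin{thm}[{\cite[Section 11]{GPSDescent}; see also \cite{ASViterbo, Syl}}]\label{Viterbo}
Let $X$ be obtained from a Weinstein domain $X_0$ of real dimension $2n$ by attaching a Weinstein cobordism. The Viterbo restriction $\W(X)\rightarrow\W(X_0)$ is the quotient by the cocores of the handles of index $n$ in the cobordism. It sends a brane on which the Liouville form vanishes to its intersection with $X_0$.
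\end{thm}

\begin{thm}[{\cite[Section 1]{GPSDescent}}]\label{Sectors}
The wrapped category of a Weinstein sector is that of its convex completion, stopped at the core of the boundary hypersurface. Moreover:
\begin{enumerate}
\item The K\"unneth functor is a quasi-equivalence for Weinstein sectors.
\item Attaching subcritical handles away from the stop induces a quasi-equivalence.
\item Removing a mostly Legendrian part of a stop takes the quotient by its linking discs.
\end{enumerate}
The equivalences in (1) and (2) are natural for inclusions of sectors.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1 and Sections 5 and 7]{GPSMicro}}]\label{Sheaves}
Let $M$ be a real analytic manifold, and let $\Lambda\subseteq S^*M$ be closed, subanalytic and isotropic.
\begin{enumerate}
\item There is a quasi-equivalence $\W(T^*M,\Lambda)^{\mathrm{op}}\simeq\Sh_\Lambda(M)^c$. Stop removal corresponds to the left adjoint of the inclusion of categories of sheaves. A cotangent fibre away from the projection of $\Lambda$ corepresents the stalk.
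\item If $N\subseteq M$ is a compact domain whose outward conormal misses $\Lambda$, then $L_N$ corepresents sections over $\operatorname{int}N$.
\item A Weinstein manifold can be deformed to a real analytic one with subanalytic core, and a Liouville hypersurface embedding of an analytic domain into $S^*M$ can be approximated by analytic ones.
\end{enumerate}
\end{thm}

Part (2) comes from the construction of the equivalence. When the stop is the conormal of a triangulation, the conormal of a constructible open set corresponds to the constant sheaf on that set, extended by zero. The general case follows by stop removal.

\begin{thm}\label{TorusFacts}
Let $A$ be the group ring of $\pi_1(T^n)$.
\begin{enumerate}
\item \emph{(Abouzaid \cite{Abo11, Abo12}.)} There is a quasi-equivalence $\W(T^*T^n)\simeq\perf A$ which sends a cotangent fibre to $A$. Floer cohomology with the zero section, equipped with a rank one local system over a field, is the module given by the corresponding point of $\Spec A$.
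\item \emph{(Hopkins, Neeman \cite{Nee}; Thomason and Trobaugh \cite{TT}.)} A perfect complex with support $Z$ split-generates all perfect complexes supported on $Z$, and the quotient of $\perf A$ by these is $\perf(\Spec A\setminus Z)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{hPrinciple}
\begin{enumerate}
\item \emph{(\cite[Proposition 2.3]{EGL}.)} After a Weinstein homotopy, a regular Lagrangian disc is the cocore of the last handle attached.
\item \emph{(\cite[Chapter 13]{CE}.)} Consider a cobordism of real dimension $2d\geq6$ with handles of index at most $d$. If a Weinstein structure near its negative boundary extends as a non-degenerate two-form, then it extends as a Weinstein structure with these handles, in the same relative homotopy class.
\item \emph{(\cite[Chapter 14]{CE}.)} Two subcritical Weinstein structures on a domain of real dimension at least six are Weinstein homotopic if their symplectic forms are homotopic as non-degenerate two-forms.
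\end{enumerate}
\end{thm}

\end{document}
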